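# Foam evaluation in four dimensions and equivariant Kronheimer–Mrowka homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a closed formula for the Kronheimer–Mrowka instanton invariant of any closed foam in any closed oriented 4-manifold. The formula holds in an equivariant refinement of their theory, whose rank on every web in $\mathbb R^3$ is the number of Tait colorings.

## 1. Introduction

This paper computes the Kronheimer–Mrowka invariant of every closed foam by a sum over colorings. The functor $J^\sharp$ of [KM19a] assigns a vector space over the two-element field $\mathbf k$ to a web (a trivalent graph) in a closed oriented 3-manifold. It assigns a linear map to a foam in a four-dimensional cobordism. A closed foam receives an element of $\mathbf k$, which counts anti-self-dual $SO(3)$ connections on an orbifold. Kronheimer and Mrowka proved that $J^\sharp$ is nonzero on bridgeless planar webs, and proposed to reach the four-color theorem by relating it to Tait colorings.

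Khovanov and Robert [KR21], building on [RW20], constructed a combinatorial model for foams in $\mathbb R^3$. Their evaluation takes values in symmetric polynomials in $X_1,X_2,X_3$, and its constant term is denoted $J^\flat$. The model left three matters open.

- The variables $X_i$ had no gauge-theoretic meaning.
- There was no formula for foams in four dimensions. Indeed, [KR21] shows that the rules defining $J^\flat$ are inconsistent on a pre-foam containing a Klein bottle.
- The relation to instantons was conjectural. Boozer [Boo23] has since shown that $J^\flat$ and $J^\sharp$ are different functors.

Let $F$ be a closed foam, possibly with dots, in a closed connected oriented 4-manifold $M$. In Section 3 we define an instanton count
$$\Phi(M,F)\in S=\mathbf k[X_1,X_2,X_3]/(X_1+X_2+X_3),$$
whose constant term is $J^\sharp(M,F)$. The ring $S$ is the cohomology of the Klein four-group $V$, which acts on the configuration spaces used to define $J^\sharp$. Our main result, Theorem 4.8, is the formula
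$$
\Phi(M,F)=(X_1X_2X_3)^{b^+(M)-b_1(M)}\sum_c\frac{\prod_{\text{dots }x}X_{c(x)}}{\prod_{i<j}(X_i+X_j)^{\frac12\chi(F_{ij}(c))+\frac14e(F_{ij}(c))}}. \tag{1}
$$
The sum is over the colorings of Section 2.1. For $M=S^4$ these assign $1,2,3$ to the facets, with three different colors along each seam. The surface $F_{ij}(c)$ consists of the facets colored $i$ or $j$. It may be non-orientable, and $e$ is its normal Euler number.

It follows that a foam with nonzero invariant is colorable, that instantons of positive action contribute nothing, and that the invariant depends only on the oriented homeomorphism type of $(M,F)$. For $F\subset\mathbb R^3$ the Euler numbers vanish, and (1) becomes the Khovanov–Robert formula. Conjecture 8.10 of [KM19a] is the constant term of this special case.

The right side of (1) is the contribution of the flat connections. The difficulty lies in the moduli spaces of positive action, which have ends where bubbles form on a reducible connection. We avoid analyzing these ends. In Section 4 we split $\Phi$ into one term for each coloring, and show that the ratio of each term to its predicted value is invariant under surgery. The ratios for $M$ and $-M$ are then inverse to each other, and a degree argument forces both to be $1$.

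In Section 5 we extend $\Phi$ to a homology theory $J^\sharp_V$ for webs in $\mathbb R^3$. Its rank is the number of Tait colorings, whether or not the web is planar (Theorem 5.2). For a planar web, the Khovanov–Robert state space embeds with full rank in $J_V^\sharp$ modulo torsion.

Other deformations of instanton homology are known to count Tait colorings of planar webs [KM19b, KM25]. Equivariant instanton theories for connected groups appear in [AB96, ME19, DS19]. Our model for equivariance is that of Seidel and Smith [SS10]. The use of gluing matrices of bounded rank goes back to [BHMV95, FLS07]. Rasmussen [Ras05] and Tanaka [Tan06] evaluated knotted closed surfaces in Khovanov homology by passing to a semisimple deformation, and our argument shares that idea.

We do not determine the torsion of $J_V^\sharp$. Our results therefore do not compute $\dim J^\sharp$ of a web, and do not reprove the four-color theorem.

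## 2. Foams in 4-manifolds and their evaluations

### 2.1. Bifolds and colorings

Let $G_1,G_2,G_4,G_8$ be the groups of diagonal matrices in $SO(1),\dots,SO(4)$, indexed by their orders. They act on Euclidean spaces, balls and spheres through the first coordinates. A *bifold* [KM19a] is an oriented smooth orbifold of dimension three or four modeled on these actions. Its underlying space is a manifold.

In dimension three the singular set is a web. In dimension four it is a foam, whose facets, seams and seam vertices have local groups $G_2$, $G_4$ and $G_8$. We write $Z=(M,F)$ for the bifold with underlying manifold $M$ and singular set $F$, and put
$$\mathcal H(Z)=H_1(M\setminus F;\mathbf k).$$
Each facet has a meridian in $\mathcal H(Z)$.

Grade $S$ by $\deg X_i=1$, which is half the grading of [KR21]. Then $S_1=\{0,X_1,X_2,X_3\}$. Put
$$\mathcal D=X_1X_2X_3,\qquad S_{\mathcal D}=S[\mathcal D^{-1}].$$
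When $i,j,k$ denote colors, they are distinct, so that $X_i+X_j=X_k$.

**Definition 2.1.** A *coloring* of $Z$ is a linear map $c:\mathcal H(Z)\to S_1$ that is nonzero on every meridian. A facet has color $i$ if $c$ sends its meridian to $X_i$.

The same definition applies in dimension three and to bifolds with boundary. The three meridians at a seam sum to zero, so their colors are distinct. When $M$ is a sphere, Alexander duality identifies colorings with Tait colorings of a web, or with the pre-admissible colorings of a foam in the sense of [KR21].

For closed $Z$, the closure $F_{ij}(c)$ of the facets colored $i$ or $j$ is a closed locally flat surface in $M$.

Let $V\subset SO(3)$ be the diagonal subgroup, and let $v_i\in V$ be the half-turn about the $i$-th axis. We identify $V$ with $S_1$ by $v_i\mapsto X_i$. We also identify $H^*(BV;\mathbf k)$ with $S$, so that $X_k$ is $w_1$ of the representation on the $k$-th axis. A coloring defines a flat orbifold bundle $\ell_1\oplus\ell_2\oplus\ell_3$ with structure group $V$.

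### 2.2. Evaluation

Let $Z=(M,F)$ be closed, connected and four-dimensional. For a coloring $c$, set
$$n_k(c)=b_1(M)-b^+(M)+\tfrac12\chi(F_{ij}(c))+\tfrac14e(F_{ij}(c)).$$

**Lemma 2.2.** *Let $h^0,h^1,h^+$ be the dimensions of $H^0$, $H^1$ and the self-dual part of $H^2$ of $Z$ with coefficients in $\ell_k$. Then $n_k(c)=1-(h^0-h^1+h^+)$. In particular, $n_k(c)$ is an integer.*

*Proof.* The bundle $\ell_k$ defines a double cover $\widetilde M\to M$ branched along $F_{ij}$. Its cohomology is the anti-invariant part of $H^*(\widetilde M;\mathbb R)$. We have
$$\chi(\widetilde M)=2\chi(M)-\chi(F_{ij}),\qquad \sigma(\widetilde M)=2\sigma(M)-\tfrac12e(F_{ij}),$$
the second by the $G$-signature theorem. Now apply $b_0-b_1+b^+=\frac12(\chi+\sigma)$ to $\widetilde M$ and to $M$, and subtract. ∎

A *decoration* is an element $f\in S_{\mathcal D}\otimes\operatorname{Sym}\mathcal H(Z)$, where $\mathcal H(Z)$ has degree one. A dot on a facet stands for the meridian of that facet. Substituting $c(\gamma)$ for each $\gamma\in\mathcal H(Z)$ gives $f(c)\in S_{\mathcal D}$.

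**Definition 2.3.** The *evaluation* of a decorated bifold is
$$\langle Z;f\rangle=\sum_cf(c)\,\langle Z,c\rangle,\qquad \langle Z,c\rangle=\prod_{k=1}^3X_k^{-n_k(c)}.$$

When $f$ is a product of dots, this is the right side of (1).

**Example 2.4.**

1. A connected surface $F\subset S^4$ with $n$ dots evaluates to $\sum_iX_i^n(X_jX_k)^{g-1}$, where $g=1-\frac12\chi(F)-\frac14e(F)$. Klein bottles with $e=4,0,-4$ evaluate like orientable surfaces of genus $0,1,2$. So the evaluation is not a function of the abstract pre-foam.

2. The bifold $S^4$ has one coloring, with $\langle Z,c\rangle=1$. The unknotted sphere $S^4/G_2$ has three, with $\langle Z,c\rangle=(X_jX_k)^{-1}$. The theta foam $S^4/G_4$ and the suspended tetrahedron $S^4/G_8$ have six each, with $\langle Z,c\rangle=\mathcal D^{-1}$.

3. The bifolds $S^1\times S^3$ and $S^1\times (S^3/G_2)$ have four and twelve colorings, all with $\langle Z,c\rangle=\mathcal D^{-1}$.

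We call the six bifolds in (2) and (3) *basic*.

## 3. Equivariant instanton invariants

### 3.1. Marked connections

We recall the setting of [KM19a, §§2–4]. A bifold connection is an orbifold $SO(3)$ connection for which the local group of every facet acts nontrivially on the fiber.

Let $H\subset S^3$ be a Hopf link contained in a ball $U$, and put $Y_H=(S^3,H)$. For closed connected bifolds $Y$ and $Z$ of dimensions three and four, set
$$Y^\sharp=Y\,\#\,Y_H,\qquad Z^\sharp=Z\,\#\,(\mathbb R\times Y_H).$$
The sums are formed at nonsingular points away from $U$.

Fix an $SO(3)$ bundle on $U\setminus H$ with $w_2\ne0$ on the peripheral tori. A *marking* is an isomorphism with this bundle over $U\setminus H$, or over $\mathbb R\times(U\setminus H)$, taken up to gauge transformations that lift to $SU(2)$.

A marked connection has no nontrivial automorphism. Such an automorphism would reduce the bundle over $U$ to an $SO(2)$ orbifold bundle. Its Euler number on a peripheral torus would vanish by Stokes' theorem, contrary to $w_2\ne0$.

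The group $H^1(U\setminus H;\mathbf k)$ acts on marked connections by changing the marking. On $Y_H$ there is a single flat marked connection $\theta$. It has holonomy $V$, and its unmarked automorphism group $V$ maps isomorphically to $H^1(U\setminus H;\mathbf k)$. This gives our action of $V$.

The flat marked connections on $Z^\sharp$ form the space $\mathcal R(Z)$ of homomorphisms $\pi_1^{\rm orb}(Z)\to SO(3)$ that are nontrivial on meridians. The group $V$ acts on it by conjugation. The stabilizer of any marked connection is its unmarked automorphism group. Hence the fixed points of $V$, among all marked connections, are exactly the colorings. The same statements hold for $Y^\sharp$.

Connections on $Z^\sharp$ will be asymptotic to $\theta$ on both ends. Their action $\kappa$ is normalized so that the basic instanton on $S^4$ has $\kappa=1$. We use the following results of [KM19a, §§2–3].

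**(A1)** The anti-self-duality equation on $Z^\sharp$ has index $8\kappa-\delta(Z)$, where $\delta(Z)$ depends only on $Z$. On $S^1\times Y^\sharp$ the index is $8\kappa$. On $\mathbb R\times Y_H$ it is $8\kappa$ and is divisible by $4$; this is the $\mathbb Z/4$ grading of [KM11].

**(A2)** Uhlenbeck compactness holds. A bubble at a point with local group $G$ lowers the index by a positive multiple of $8/|G|$. Attaching a bubble of index one at a seam vertex to an isolated regular solution produces an even number of ends of a one-dimensional moduli space.

**(A3)** Holonomy perturbations approximate any smooth function on a compact finite-dimensional submanifold of the marked configuration space of $Y^\sharp$. They suffice to make critical points nondegenerate and moduli spaces regular. Regular solutions glue along nondegenerate critical points.

We take the space of perturbations to be closed under $V$. We apply (A2) and (A3) with finitely many additional parameters, as in the usual proofs of invariance.

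### 3.2. The invariant

Let $\gamma$ be a closed curve in the nonsingular part of $Z$. An $SO(3)$ bundle has two homotopy classes of trivializations over $\gamma$. These form a $V$-equivariant double cover of the space of marked connections. Let $L_\gamma$ be the associated real line bundle. For a union of curves, take the tensor product.

If $\gamma$ bounds a surface in the nonsingular part, the relative $w_2$ on that surface trivializes $L_\gamma$ equivariantly. Suppose instead that $\gamma$ is a meridian at a point $x$. The two trivializations then undo the half-turn in opposite directions, and correspond to the orientations of its axis. So $L_\gamma$ is the fixed line in the fiber at $x$, which is the bundle defining a dot in [KM19a].

Let $f=\gamma_1\cdots\gamma_s$. Choose disjoint compact connected domains $\nu_1,\dots,\nu_s\subset Z^\sharp$ that miss the seams and seam vertices. We require $\nu_a$ to contain $\gamma_a$ and a slab $[t_a,t_a+1]\times U$. *Auxiliary data* consist of a metric, a holonomy perturbation supported in a compact set, and for each $a$ a section of $L_{\gamma_a}$ that depends only on the restriction to $\nu_a$.

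Let $V$ act freely on $S^m\times S^n$ through the characters of the first two axes. Choose a generic equivariant family of auxiliary data over $S^m\times S^n$. Consider pairs $(z,A)$, modulo $V$, where $A$ solves the perturbed equation at the parameter $z$ and all $s$ sections vanish at $(z,A)$. The pairs of action $\kappa$ form a manifold of dimension
$$m+n+8\kappa-\delta(Z)-s.$$
Let $N_{m,n}\in\mathbf k$ count its zero-dimensional part, and define
$$\Phi(Z;f)=\sum_{m,n\ge0}N_{m,n}X_1^mX_2^n\ \in\ \widehat S=\mathbf k[[X_1,X_2]].$$

**Proposition 3.1.** *The series $\Phi(Z;f)$ is independent of the choices and is multilinear in the classes $\gamma_a\in\mathcal H(Z)$. For a foam with dots, its constant term is $J^\sharp$.*

*Proof.* Take a sequence in a regular moduli space of dimension $d\le1$, allowing a path of families as an extra parameter. Suppose that it loses index $\ell>0$ through bubbles or along the ends. If $j$ of the domains $\nu_a$ contain a bubble, then $\ell\ge4j$ by (A2). The limit satisfies the other $s-j$ conditions, so it lies in a regular moduli space of dimension $d-\ell+j$.

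This is possible only for $d=1$, $j=0$ and $\ell=1$. The corresponding ends are even in number by (A2). Thus $N_{m,n}$ is defined and independent of the family. Changing one domain at a time, with the others thin and in general position, shows that it is independent of the domains.

A product of sections of $L_\gamma$ and $L_{\gamma'}$ vanishes on the union of their zero sets. This gives additivity. If $\gamma_1$ bounds a surface, enlarge $\nu_1$ to contain that surface and use a nowhere vanishing section. The count is then zero.

For $m=n=0$ the parameter space is one free orbit, and the definition is that of $J^\sharp$. ∎

We extend $\Phi$ linearly to all decorations. Write $\Phi_\kappa(Z;f)$ for the contribution of action $\kappa$. For homogeneous $f$,
$$\deg\Phi_\kappa(Z;f)=\delta(Z)+\deg f-8\kappa. \tag{2}$$

### 3.3. Flat connections

**Proposition 3.2.** *We have $\Phi_\kappa=0$ for $\kappa<0$, and $\Phi_0(Z;f)=\langle Z;f\rangle$. For every coloring $c$, the degree of $\langle Z,c\rangle$ is $\delta(Z)$.*

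*Proof.* An anti-self-dual connection has $\kappa\ge0$, with equality only if it is flat. Using small perturbations gives the first claim.

For $\kappa=0$ the unperturbed moduli space is the compact set $\mathcal R(Z)$. Choose a finite-dimensional $V$-invariant space of perturbations that maps onto the cokernel of the linearized equation at each point of $\mathcal R(Z)$. Let $B$ be a small invariant open ball in it. Let $N$ be the space of pairs $(\pi,A)$, where $\pi\in B$ and $A$ is a $\pi$-perturbed solution of action zero.

Then $N$ is a smooth $V$-manifold. The projection $q:N\to B$ is proper, since there is too little energy for bubbling or breaking. Using families with values in $B$, we get
$$\Phi_0(Z;\gamma_1\cdots\gamma_s)=q_!\Big(\prod_aw_1(L_{\gamma_a})\Big)\in H_V^*(B)=S.$$

At a coloring $c$, the group $V$ acts on the deformation complex through its action on $\ell_1\oplus\ell_2\oplus\ell_3$. There are no nonzero invariant vectors, so $c$ solves the equation for every invariant $\pi$. Hence $N^V$ is the union of the sets $B^V\times\{c\}$. The localization theorem for elementary abelian 2-groups [AP93] gives
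$$\Phi_0=\sum_c\frac{\prod_aw_1(L_{\gamma_a}|_c)}{\operatorname{Eu}(\operatorname{ind}_c)},$$
where $\operatorname{ind}_c$ is the index, a virtual representation of $V$, and $\operatorname{Eu}$ is its mod 2 Euler class.

The multiplicity of the $k$-th character in $\operatorname{ind}_c$ is the index on $Z^\sharp$ with coefficients in $\ell_k$. The cylinder contributes $0$, the summand $Z$ contributes $-(h^0-h^1+h^+)$, and the connected sum adds $1$. By Lemma 2.2 the multiplicity is $n_k(c)$. Therefore $\operatorname{Eu}(\operatorname{ind}_c)=\langle Z,c\rangle^{-1}$. By (A1), $\sum_kn_k(c)=-\delta(Z)$.

Finally, $v\in V$ preserves a trivialization over $\gamma$ up to homotopy exactly when the lifts of $v$ and $c(\gamma)$ to $SU(2)$ commute. If $c(\gamma)=0$, this always holds. If $c(\gamma)=X_i$, it holds for $v\in\{1,v_i\}$. In both cases $w_1(L_\gamma|_c)=c(\gamma)$. ∎

### 3.4. Cutting along a web

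Let $Y$ be a closed connected three-dimensional bifold. Its *gluing matrix* has a row for each decorated compact connected bifold $(W,f)$ with $\partial W=Y$. It has a column for each $(W',f')$ with $\partial W'=-Y$. The entries are $\Phi(W\cup_YW';ff')$. Ranks are taken over the field of fractions.

**Proposition 3.3.** *Suppose that some holonomy perturbation of the Chern–Simons functional on $Y^\sharp$ has exactly $N$ critical points, all nondegenerate. Then the gluing matrix of $Y$ has rank at most $N$.*

*Proof.* We follow the Borel construction of [SS10].

*Flow lines.* On each factor of $EV=S^\infty\times S^\infty$, take the flow that multiplies the coordinate $x_j$ by $e^{-jt}$ and rescales to unit length. It commutes with $V$ and with the two coordinate shifts. Its rest points are pairs of signed basis vectors.

Let $O_{m,n}\subset S^m\times S^n$ be the set where the first and last coordinates of both factors are nonzero. Then $EV$ is the disjoint union of the shifts of these sets. We say that a parametrized flow line in a shift of $O_{m,n}$ has *type* $(m,n)$. Such lines move in families of dimension $m+n$, and types add under breaking.

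Call a family of data over $EV$ *periodic* if it is $V$-equivariant and invariant under both shifts. Periodic families are built by induction on $m+n$. The values on $(S^m\times S^n)\setminus O_{m,n}$ are prescribed by earlier steps, and those on $O_{m,n}/V$ may be varied freely.

*Trajectories.* Choose a regular perturbation $\pi_0$ on $Y^\sharp$ with $N$ critical points. Extend it to a periodic family $\pi$ that equals $\pi_0$ near one point of $S^0\times S^0$. A *trajectory* is a pair $(w,A)$, modulo $V$ and shifts, where $w$ is a flow line and $A$ solves the equation on $\mathbb R\times Y^\sharp$ with perturbation $\pi(w(t))$. The action of $V$ identifies each limit of $A$ with a critical point of $\pi_0$.

A nonconstant flow line embeds in $O_{m,n}/V$. Varying $\pi$ therefore gives time-dependent perturbations along it, and by (A3) all trajectories are regular for generic $\pi$. Translation then shows that a nonconstant trajectory has formal dimension at least one. On $Y_H$ we take $\pi=0$, and the same conclusion follows from (A1).

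*Factorization.* Form $(W\cup_YW')^\sharp$ at a point of $Y$, so that it splits as $W^\sharp\cup_{Y^\sharp}W'^\sharp$. For a monomial $f$, choose generic periodic auxiliary data on $W^\sharp$ and attach a cylinder along $Y^\sharp$. Given a flow line $w$, use the data at $w(0)$ on $W^\sharp$ and the perturbation $\pi(w(t))$ on the cylinder.

Count the isolated solutions with limit $\mathfrak a$, giving weight $X_1^mX_2^n$ to those of type $(m,n)$. This defines $\psi_{\mathfrak a}(W,f)\in\widehat S$. Define $\psi'_{\mathfrak a}(W',f')$ in the same way. We claim that
$$\Phi(W\cup_YW';ff')=\sum_{\mathfrak a}\psi_{\mathfrak a}(W,f)\,\psi'_{\mathfrak a}(W',f'). \tag{3}$$

Fix $(m,n)$ and insert a neck $[-T,T]\times Y^\sharp$. For $z\in S^m\times S^n$, let $w$ be the flow line with $w(0)=z$. Use the data at $w(-T)$ on $W^\sharp$, the perturbation $\pi(w(t))$ on the neck, and the data at $w(T)$ on $W'^\sharp$. This is an equivariant family of the kind used in Section 3.2.

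As $T\to\infty$, solutions of formal dimension zero subconverge to a solution on $W^\sharp$, a chain of trajectories, and a solution on $W'^\sharp$. The two solutions have nonnegative dimension. Each nonconstant trajectory costs at least one dimension, and so does each bubble, as in Proposition 3.1. Hence neither occurs.

The limit is therefore a pair of isolated solutions with a common critical point, whose types add to $(m,n)$. By (A3), each such pair glues to exactly one regular solution for large $T$. This proves (3), which expresses the gluing matrix as a sum of $N$ matrices of rank at most one. ∎

## 4. Relations between evaluations

### 4.1. Small examples

**Lemma 4.1.** *Let $Z$ be basic and $f=\gamma_1\cdots\gamma_s$. Assume $s\le3$ if $Z$ is $S^4/G_4$ or $S^4/G_8$, and $s\le5$ otherwise. Then $\Phi(Z;f)=\langle Z;f\rangle$.*

*Proof.* By Proposition 3.2 it suffices to show that the degree (2) is negative when $\kappa>0$. For $S^4/G_4$ and $S^4/G_8$ this holds because $\delta=-3$.

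Each of the other four bifolds is covered, with degree at most two, by $S^4$ or $S^1\times S^3$. On these manifolds $w_2$ vanishes, so $SO(3)$ bundles have integral action. Thus $\kappa\in\frac12\mathbb Z$ on $Z$. A bundle on $Z^\sharp$ is trivial over the connected-sum sphere, so (A1) gives $\kappa\in\frac12\mathbb Z$ on $Z^\sharp$ too. For $\kappa>0$ the degree is at most $\delta+s-4$.

For $S^4$ we have $\delta=0$ and $\mathcal H=0$, so only $s=0$ matters. In the remaining cases $\delta\le-2$. ∎

We call the following three-dimensional bifolds *small*:

- $S^3/G$ and $(S^3/G)\,\#\,(S^3/G)$, for $G=G_1,G_2,G_4$;
- $S^1\times(S^2/G)$, for $G=G_1,G_2$.

**Lemma 4.2.** *For small $Y$, the rank of the gluing matrix is at most the number of colorings of $Y$.*

*Proof.* Let $\Pi=\pi_1^{\rm orb}(Y)$. The spaces of flat connections are as follows.

| $Y$ | $\Pi$ | $\mathcal R(Y)$ | colorings |
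|---|---|---|---|
| $S^3/G$ | $G$ | a point, $\mathbb{RP}^2$, $SO(3)/V$ | $1,3,6$ |
| $(S^3/G)\#(S^3/G)$ | $G*G$ | squares of the above | $1,9,36$ |
| $S^1\times S^2$ | $\mathbb Z$ | $SO(3)$ | $4$ |
| $S^1\times(S^2/G_2)$ | $\mathbb Z\times G_2$ | two circle bundles over $\mathbb{RP}^2$ | $12$ |

In the last row, a point of $\mathcal R(Y)$ is a half-turn together with an element of its centralizer $O(2)$.

The kernel of the Hessian at a flat connection on $Y^\sharp$ is
$$H^1(\Pi*V;\mathfrak{so}_3)\cong Z^1(\Pi;\mathfrak{so}_3).$$
For finite $\Pi$ this is the tangent space of the conjugation orbit. For a free product it is the direct sum of the cocycle spaces of the factors. For $\Pi=\mathbb Z\times G$ we have $\dim H^1=\dim H^0$, so $Z^1$ has dimension three. Thus $\mathcal R(Y)$ is a Morse–Bott critical manifold in every case.

There are Morse functions with three critical points on $\mathbb{RP}^2$, with four on $SO(3)$, and with six on any circle bundle over $\mathbb{RP}^2$, including $SO(3)/V$. So $\mathcal R(Y)$ has a Morse function with as many critical points as $Y$ has colorings. By (A3), a small holonomy perturbation has that many critical points, all nondegenerate. Apply Proposition 3.3. ∎

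### 4.2. Splitting by colorings

Let $p(x)=(x+X_1)(x+X_2)(x+X_3)$.

**Proposition 4.3 (Dot relations).** *For every closed connected $Z$, decoration $f$, meridian $\mu$ and class $\gamma\in\mathcal H(Z)$,*
$$\Phi(Z;p(\mu)f)=0,\qquad \Phi(Z;\gamma\,p(\gamma)f)=0.$$

*Proof.* Suppose that a matrix of rank at most $N$ has an invertible $N\times N$ submatrix. Then the corresponding $N$ columns span all columns, so a row that vanishes on them is zero. We apply this twice, using Lemma 4.2.

A point of a facet has a neighborhood $W=B^4/G_2$, and here $N=3$. Take the columns $(-W,\mu^b)$ for $0\le b\le2$. By Lemma 4.1, for a polynomial $g$ of degree at most three, the row $(W,g(\mu))$ has entries
$$\sum_i\frac{g(X_i)X_i^b}{X_jX_k}. \tag{4}$$
The rows $g=1,x,x^2$ form an invertible matrix, by the Vandermonde determinant. The entries vanish for $g=p$. This proves the first relation. It also shows that (4) holds for $g$ of any degree.

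Next represent $\gamma$ by an embedded loop in the nonsingular part, with neighborhood $W=S^1\times B^3$. Here $N=4$. Take as columns $B^2\times S^2$, and $(B^2/G_2)\times S^2$ with $b=0,1,2$ dots. The first gluing is $S^4$, where $\gamma=0$. The others give $S^4/G_2$, where $\gamma$ is a meridian.

So the row $(W,g(\gamma))$ has entries $g(0)$ and the three sums (4). The rows $g=1,x,x^2,x^3$ form an invertible matrix, and the entries vanish for $g=xp(x)$. ∎

The roots of $xp(x)$ are the elements of $S_1$, and their differences are units of $S_{\mathcal D}$. Apply the Chinese remainder theorem to a basis of $\mathcal H(Z)$. It shows that the ring of decorations, modulo the relations of Proposition 4.3, is the ring of $S_{\mathcal D}$-valued functions on the set of colorings.

Let $\varepsilon_c$ be a homogeneous decoration of degree zero that equals $1$ at $c$ and vanishes at all other linear maps $\mathcal H(Z)\to S_1$. Lagrange interpolation provides one. Put $\phi(Z,c)=\Phi(Z;\varepsilon_c)$. Then
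$$\Phi(Z;f)=\sum_cf(c)\,\phi(Z,c). \tag{5}$$

Define the ratio
$$r(Z,c)=\phi(Z,c)/\langle Z,c\rangle\ \in S_{\mathcal D}.$$
By (2) and Proposition 3.2,
$$r(Z,c)=1+(\text{terms of negative degree}). \tag{6}$$
In particular, $\phi(Z,c)\neq0$. For disconnected $Z$, define $r$ as the product over the components.

**Lemma 4.4.** *For every coloring of a basic bifold, $r=1$.*

*Proof.* By (5), it suffices to see that the monomials covered by Lemma 4.1 span the functions on colorings.

For $S^4/G_4$ and $S^4/G_8$, use $\mu_1^a\mu_2^b$ with $a\le2$ and $b\le1$, where $\mu_1,\mu_2$ are two meridians at a seam. In the other cases use $\mu^a\gamma^b$ with $a\le2$ and $b\le3$, where $\mu$ is the meridian and $\gamma$ is the circle factor. Omit either class if it is absent. ∎

**Lemma 4.5 (Exchange relation).** *Let $Y$ be small, with a fixed coloring. Let $W_1,W_2$ be connected colored bifolds bounding $Y$, and let $W_1',W_2'$ be connected colored bifolds bounding $-Y$. Then*
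$$r(W_1\cup W_1')\,r(W_2\cup W_2')=r(W_1\cup W_2')\,r(W_2\cup W_1').$$

*Proof.* The nonsingular part of $Y$ is connected. By Mayer–Vietoris, a coloring of $W\cup_YW'$ is the same as a pair of colorings that agree on $Y$.

Consider the rows $(W,\varepsilon_c)$ and the columns $(W',\varepsilon_{c'})$ of the gluing matrix. By (5), their entry is $\phi(W\cup W',c\cup c')$ if $c$ and $c'$ agree on $Y$, and is zero otherwise. So this submatrix is block diagonal, with one block for each coloring of $Y$.

Every coloring of $Y$ extends over its evident filling, which is $B^4/G$, a boundary sum of two copies of $B^4/G$, or $S^1\times(B^3/G)$. By (6), the double of that filling gives a nonzero entry. Thus every block is nonzero, and Lemma 4.2 forces every block to have rank one.

This is the stated identity with $\phi$ in place of $r$. Its part of top degree is the same identity for $\langle\,\cdot\,,\cdot\,\rangle$. Divide one identity by the other. ∎

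### 4.3. Surgery

Let $0\le k\le4$, and let $G$ be one of the local groups acting on $\mathbb R^{4-k}$. A *surgery* of closed colored bifolds is a replacement
$$S^{k-1}\times(B^{5-k}/G)\ \rightsquigarrow\ B^k\times(S^{4-k}/G)$$
in which the two colorings agree on the common part.

**Proposition 4.6.** *Surgery does not change $r$.*

*Proof.* For $k=0$ we add a component $S^4/G$, and Lemma 4.4 applies.

Suppose that $k=1$ and the two balls lie in different components $Z_1,Z_2$. Let $Z$ be the resulting sum. The exchange relation for $S^3/G$ gives
$$r(Z)\,r(S^4/G)=r(Z_1)\,r(Z_2).$$
Since $r(S^4/G)=1$, the claim follows. In particular, $r$ is multiplicative under ordinary connected sum.

Suppose that $k=1$ and the two balls lie in the same component. Join them by a neighborhood of an arc in the nonsingular part. This gives a connected piece $W_1$ with boundary $(S^3/G)\#(S^3/G)$. Enlarge it slightly, and let $W_2$ be the result of performing the surgery inside it. Then
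$$W_1\cup-W_1=(S^4/G)\,\#\,(S^4/G),\qquad W_2\cup-W_1=(S^4/G)\,\#\,(S^1\times S^3).$$
Both are connected sums of basic bifolds, so both have $r=1$ for every coloring. Apply the exchange relation with $W_1'=-W_1$, and with $W_2'$ the complement of $W_1$ in its component. It gives $r(W_2\cup W_2')=r(W_1\cup W_2')$.

For $k=2$, put $W_1=S^1\times(B^3/G)$ and $W_2=B^2\times(S^2/G)$. Their common boundary is small, and
$$W_1\cup-W_1=S^1\times(S^3/G),\qquad W_2\cup-W_1=S^4/G.$$
Both are basic, and we conclude in the same way.

For $k=3$ and $k=4$ the group $G$ is trivial. These surgeries are inverse to those with $k=2$ and $k=1$. ∎

**Corollary 4.7.** *For every closed colored bifold, $r(Z,c)\,r(-Z,c)=1$.*

*Proof.* We can build $Z$ from handles $B^k\times(B^{4-k}/G)$. Start with conical neighborhoods of the seam vertices. Next choose a handle decomposition of what remains of the seams, and thicken each handle in the normal directions. The normal orbifold bundle is trivial over a handle, so the result has the required form. Do the same for the facets, and finally for the nonsingular part.

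Let $W_t$ be the union of the first $t$ handles. Color its double $D(W_t)$ by pulling back $c$ along the folding map. Attaching $B^k\times(B^{4-k}/G)$ removes $S^{k-1}\times(B^{4-k}/G)\times[-1,1]$ from the double and inserts $B^k\times(S^{4-k}/G)$. This is a surgery. The first double is empty, and the last is $Z\sqcup-Z$. ∎

### 4.4. Kronheimer–Mrowka evaluation of closed foams

**Theorem 4.8.** *For every closed connected four-dimensional bifold $Z$ and every decoration $f$,*
$$\Phi(Z;f)=\langle Z;f\rangle.$$

*Proof.* By Corollary 4.7, each $r(Z,c)$ is a unit of the $\mathbb Z$-graded domain $S_{\mathcal D}$. In such a ring, the highest and the lowest degrees both add under multiplication, so every unit is homogeneous. By (6), $r(Z,c)=1$. Substitute in (5). ∎

**Corollary 4.9.** *Let $F$ be a closed foam with $s$ dots in a closed connected oriented 4-manifold $M$. The right side of (1) is a homogeneous polynomial, and $J^\sharp(M,F)$ is its constant term. Consequently:*

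1. *$J^\sharp(M,F)=0$ unless $F$ has a coloring and $s+\delta(M,F)=0$.*
2. *For $F\subset\mathbb R^4$, the invariant depends only on the dotted pre-foam and on the Euler numbers of its bicolored surfaces.*
3. *For $F\subset\mathbb R^3$, the polynomial $\Phi(S^4,F)$ is the image in $S$ of the evaluation of [KR21]. In particular, $J^\sharp(F)=J^\flat(F)$.*

*Proof.* Combine Theorem 4.8 with Propositions 3.1 and 3.2. For (3), a closed surface in $\mathbb R^3$ has normal Euler number zero in $\mathbb R^4$. ∎

**Remark 4.10.** In Example 2.4(1), the decoration $(\mu+X_2)(\mu+X_3)$ gives $(X_2X_3)^g$. Polynomiality therefore implies $g\ge0$. This recovers the Whitney–Massey inequality $e(F)\le4-2\chi(F)$ [Mas69].

## 5. Homology of webs

### 5.1. The equivariant complex

Let $K\subset\mathbb R^3$ be a web and put $Y=(S^3,K)$. Choose a generic periodic family $\pi$ as in Section 3.4. Let $C_V(K)$ be the free $\widehat S$-module on the critical points of $\pi_0$. Put
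$$d=\sum_{m,n}X_1^mX_2^n\,d_{m,n},$$
where $d_{m,n}$ counts nonconstant trajectories of type $(m,n)$ that are isolated modulo translation. The term $d_{0,0}$ is the differential defining $J^\sharp(K)$.

**Proposition 5.1.** *We have $d^2=0$. The homology $J_V^\sharp(K)$ is a functor from webs in $\mathbb R^3$ and dotted foams in $[0,1]\times\mathbb R^3$ to finitely generated $\widehat S$-modules. It sends the empty web to $\widehat S$, and a closed foam to multiplication by (1).*

*Proof.* The constant term of $d^2$ vanishes by [KM19a]. For $(m,n)\neq(0,0)$, consider a two-dimensional space of trajectories of type $(m,n)$. Any limit contains a trajectory with nonconstant flow line, which has dimension at least one. The cylinder has no seam vertices, so a bubble would cost at least two more dimensions. Hence the ends are the once-broken trajectories, and the coefficient of $X_1^mX_2^n$ in $d^2$ is zero.

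For the empty web, only the constant connection $\theta$ contributes. It occurs with the two flow lines of type $(1,0)$ and the two of type $(0,1)$. These cancel in pairs, so $d=0$.

A dotted foam, with generic periodic data, defines a matrix over $\widehat S$ by the count used for $\psi$ in Section 3.4. The ends of the one-dimensional moduli spaces arise from breaking or from a bubble at a seam vertex. The latter cancel by (A2), so the matrix is a chain map.

The same count for a path of periodic families gives a chain homotopy. The families used to prove (3) are periodic, so letting $T$ vary gives the composition law up to homotopy. A product foam with product data gives the identity. Independence of $\pi$ follows formally. The last assertion is Theorem 4.8. ∎

### 5.2. Rank

**Theorem 5.2.** *For every web $K\subset\mathbb R^3$, the rank of $J_V^\sharp(K)$ is the number $\operatorname{Tait}(K)$ of Tait colorings.*

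*Proof.* *Lower bound.* Every Tait coloring $t$ extends over a colored foam $W_t$ in $B^4$. Indeed, a crossing in a diagram can be removed by a saddle if its two colors agree, and by a zip if they differ. This reduces the claim to planar webs.

For a planar web, $t$ comes from a four-coloring of the regions. This determines a map $S^2\to\partial\Delta^3$ under which the web is the preimage of the dual graph. Extend it to a map $B^3\to\Delta^3$ transverse to the cone on that graph. The preimage of the cone is the required foam.

Decorate $W_t$ with the $\varepsilon_c$ of its coloring. This is a combination of dots, because meridians generate $\mathcal H(W_t)$. By Theorem 4.8, these decorated foams pair with their reverses in a diagonal matrix with nonzero diagonal. So they define $\operatorname{Tait}(K)$ independent classes over the field of fractions.

*Upper bound.* We first choose a $V$-invariant perturbation $\pi_V$ with nondegenerate critical points. At a point with stabilizer $V'$, averaging and (A3) approximate any $V'$-invariant 2-jet on a finite-dimensional invariant subspace of the tangent space. Sard's theorem on each isotropy stratum then shows that a generic invariant perturbation is nondegenerate, as in [Was69].

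Let $\mathfrak C$ be the finite $V$-set of critical points. The fixed points of $V$ in the configuration space are isolated, and hence critical. So $|\mathfrak C^V|=\operatorname{Tait}(K)$.

For a path from $\mathfrak a$ to $\mathfrak b$, let $\mathcal E$ be the drop of the $\pi_V$-perturbed functional, normalized like $\kappa$. By (A1), the index of a loop is $8\mathcal E$. Hence there is a function $\lambda:\mathfrak C\to\mathbb R$ with
$$\operatorname{ind}=8\mathcal E+\lambda(\mathfrak a)-\lambda(\mathfrak b).$$
By averaging, we may take $\lambda$ to be $V$-invariant.

Now take $\pi$ close to $\pi_V$ on $S^m\times S^n$ for all $m+n\le|\mathfrak C|$. The generators of $C_V(K)$ are then identified with $\mathfrak C$. Compactness shows that, if $\pi$ is close enough, every trajectory contributing to these $d_{m,n}$ has $\mathcal E\ge0$, and those with $\mathcal E=0$ are nearly constant. The connection in a contributing trajectory has index $1-m-n$. Therefore
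$$m+n\le1-\lambda(\mathfrak a)+\lambda(\mathfrak b), \tag{7}$$
with equality exactly when $\mathcal E=0$.

A nearly constant connection has index zero, so equality forces $m+n=1$. For each flow line of such a type and each critical point, the implicit function theorem gives exactly one nearly constant solution. The endpoints of the two flow lines of type $(1,0)$ differ by $v_2$, and those of type $(0,1)$ differ by $v_1$. So the terms with equality in (7) add up to
$$d'=X_1(1+v_2)+X_2(1+v_1).$$

On a fixed point, $d'$ is zero. On an orbit of size two it is $X_k(1+v)$ for some $k$, where $v$ exchanges the two points. On a free orbit it is a tensor product of two such complexes. Thus $d'$ is acyclic over the field of fractions on every nontrivial orbit. Its rank is
$$\rho=\tfrac12\big(|\mathfrak C|-|\mathfrak C^V|\big).$$

Choose a nonzero $\rho\times\rho$ minor of $d'$. Since $d'$ preserves orbits, $\lambda$ has the same sum over the rows of this minor as over its columns. In each term of the corresponding minor of $d$, the bounds (7) therefore add up to $\rho$. The part of degree $\rho$ of that minor involves only types with $m+n\le\rho\le|\mathfrak C|$, and requires equality in (7) for every factor. So it equals the chosen minor of $d'$.

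Hence $d$ has rank at least $\rho$, and its homology has rank at most $|\mathfrak C|-2\rho=\operatorname{Tait}(K)$. ∎

### 5.3. Planar webs

For a planar web $\Gamma$, let $\langle\Gamma\rangle_{\widehat S}$ be the state space of [KR21, §4.1] for the base change to $\widehat S$. It is the free module on foams in a half-space of $\mathbb R^3$ with boundary $\Gamma$, divided by the kernel of the evaluation pairing.

**Corollary 5.3.** *Sending a foam to its instanton class defines an injection*
$$\langle\Gamma\rangle_{\widehat S}\ \hookrightarrow\ J_V^\sharp(\Gamma)/\text{torsion}.$$
*It commutes with the maps induced by foams in $\mathbb R^2\times[0,1]$, and its cokernel is a torsion module.*

*Proof.* For planar $\Gamma$, the foams $W_t$ in the proof of Theorem 5.2 lie in three dimensions. By that theorem, their decorated classes form a basis of $J_V^\sharp(\Gamma)$ over the field of fractions. Their reverses form a basis of the dual space.

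So a combination of foams gives a torsion class exactly when it pairs to zero with every foam in the opposite half-space. By Corollary 4.9(3), this is the relation defining $\langle\Gamma\rangle_{\widehat S}$. Compatibility with foams follows from Proposition 5.1. ∎

By Theorem 5.2, the four-color theorem is the statement that $J_V^\sharp(\Gamma)$ is not a torsion module for any bridgeless planar web $\Gamma$. It would be interesting to describe the torsion submodule combinatorially.
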